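\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\KL}{KL}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Polynomial Bogolyubov for symmetric groups via exchangeability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symmetric and alternating groups satisfy a polynomial
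Bogolyubov lemma at every density. There is an absolute constant $C$ such that
whenever $A\subseteq S_n$ has density $\alpha$, the set $(AA^{-1})^C$ contains
a product of alternating groups on disjoint sets whose index in $A_n$ is at
most $\alpha^{-C}$. A result of this kind was previously known for
$\alpha\ge\exp(-n^{1-\epsilon})$, with constants depending on $\epsilon$.
We also determine the optimal exponent: a product of $O_\epsilon(1)$ copies of
$AA^{-1}$ always contains a subgroup of density at least $\alpha^{1+\epsilon}$.
The proof replaces hypercontractivity by an approximate exchangeability
property of products of independent random permutations.
\end{abstract}
\maketitle

\section{Introduction}

Bogolyubov's lemma \cite{Bog} finds a large subspace in the fourfold sumset of
a dense set $A\subseteq\mathbb F_2^n$. The polynomial Bogolyubov conjecture
predicts that if $A$ has density $\alpha$, then a bounded sumset of $A$
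contains a subspace of density $\alpha^{O(1)}$. Sanders \cite{San} obtained
codimension $O(\log^4(1/\alpha))$. The exponent was recently lowered to $3$
\cite{Fei,HKL}, and to $2$ with more summands \cite{PRS}, but the conjecture
remains open. Evra, Kindler and Lifshitz \cite{EKL} proved its analogue for
$\mathrm{SL}_n(\mathbb F_q)$, uniformly in $n$, $q$ and $\alpha$.

For permutations, only very dense sets have been within reach. Keevash and
Lifshitz \cite[Thm.~1.3]{KL} showed that if $A=A^{-1}\subseteq A_n$ has density
$\alpha\ge\exp(-cn^{1-1/M})$, where $M<\log n$, then $A^{8M}$ contains a
pointwise stabilizer of density at least $\alpha^{5M}$. The constants are
unbounded as $\log(1/\alpha)$ approaches $n$, and the theorem does not apply
when $\log(1/\alpha)$ lies between $n$ and $n\log n$. As they point out, the
subgroup $S_{n/2}\times S_{n/2}$ is an obstacle to extending their method below
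density $2^{-n}$: it is pseudorandom in their sense, yet it does not grow.

In this work we remove the restriction on the density. We write
$\mu(A)=|A|/n!$ for $A\subseteq S_n$. The example above shows that pointwise
stabilizers have to be replaced by a larger class of subgroups.

\begin{defn}
Let $\cP$ be a partition of a finite set. Its \emph{Young subgroup} and its
\emph{alternating Young subgroup} are
\[
\Sym(\cP)=\prod_{\Delta\in\cP}\Sym(\Delta),\qquad
\Alt(\cP)=\prod_{\Delta\in\cP}\Alt(\Delta).
\]
\end{defn}

\begin{thm}\label{thm:main}
There exists $C\in\N$ such that for every $n$ and every nonempty
$A\subseteq S_n$, the set $(AA^{-1})^C$ contains an alternating Young subgroup
whose index in $A_n$ is at most $\mu(A)^{-C}$.
\end{thm}

The same statement follows for $A\subseteq A_n$ with density measured in $A_n$,
since $AA^{-1}=A_n$ when that density exceeds $1/2$.

\subsection{The optimal exponent}

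The case where $A$ is a subgroup shows that the exponent of $\mu(A)$ in such a
theorem cannot be smaller than $1$. If arbitrary subgroups are allowed, every
larger exponent is attained.

\begin{thm}\label{thm:sharp}
For every $\epsilon>0$ there exists $C\in\N$ such that for every $n$ and every
nonempty $A\subseteq S_n$, the set $(AA^{-1})^C$ contains a subgroup $H$ with
$\mu(H)\ge\mu(A)^{1+\epsilon}$.
\end{thm}

This has content for much smaller sets than Theorem~\ref{thm:main} does. If
$|A|\ge(n!)^{\delta}$, then a product of $O_{\delta,\epsilon}(1)$ copies of
$AA^{-1}$ contains a subgroup of order at least $|A|^{1-\epsilon}$. Young
subgroups no longer suffice here, as $A$ may be a diagonal copy of $A_{n/2}$.

\subsection{Approximate subgroups}

Throughout, a subset $S$ of a group is \emph{symmetric} if $1\in S=S^{-1}$. On
the way to Theorem~\ref{thm:sharp} we show that for sets of small tripling the
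number of factors can be kept absolute.

\begin{thm}\label{thm:approx}
There exists $C\in\N$ such that the following holds for every $\delta\in(0,1)$
and every $n\ge n_0(\delta)$. If $S\subseteq S_n$ is symmetric and
$|S^3|\le n^{\delta^8n}|S|$, then $S^C$ contains a subgroup of order at least
$n^{-C\delta n}|S|$ that is isomorphic to a direct product of alternating
groups.
\end{thm}

\subsection{Methods}

For a partition $\cP$ of an $n$-element set, let $\cP(p)$ be the block
containing $p$, and put $W(\cP)=\sum_p\log|\cP(p)|$. Since $m!\ge(m/e)^m$,
\begin{equation}\label{eq:W}
W(\cP)-2n\le\log|\Alt(\cP)|\le\log|\Sym(\cP)|\le W(\cP).
\end{equation}
All three theorems rest on the following statement.

\begin{thm}\label{thm:young}
There exists $C_1\in\N$ such that the following holds. Let $\cP$ be a partition
of an $n$-element set, and let $S\subseteq\Sym(\cP)$ be symmetric with
$|S|\ge e^{-d}|\Sym(\cP)|$. Then $\Alt(\cQ)\subseteq S^{C_1}$ for a refinement
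$\cQ$ of $\cP$ with $W(\cQ)\ge W(\cP)-C_1(d+n)$.
\end{thm}

Suppose for simplicity that $\cP$ has one block. Improving a subgroup step by
step costs a constant factor in word length per step, so we have to reach
blocks of size $n^{\Omega(1)}$ in a single step. For this we study a product
$\sigma=UhV$, where $U$ and $V$ are independent random elements of $S$ and
$h\in S^2$ is fixed. We label the edges $x\mapsto h(x)$ so that, when tested
against the conditional distributions of $U$ and $V$, the edges with a given
label behave like a matrix of rank one. If two points pass through edges with
the same label, then exchanging their images barely changes the law of
$\sigma$. This gives approximate invariance under the symmetric groups of many
disjoint sets of polynomial size.

A covering lemma for direct products turns approximate invariance into exact
surjectivity, and taking products of conjugates then yields a subgroup.
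Finally, we merge its blocks by routing permutations through the bipartite
graph formed by its blocks and those of one conjugate.

\subsection{Relations with previous works}

Helfgott and Seress \cite[Prop.~3.15]{HS} found a large alternating group in a
product of polynomial length, for sets of density $\rho^n$ with $\rho>1/2$, as
a step in their diameter bound. The results of \cite{KL,EKL} use level
inequalities for global functions, which we do not need.

Several of our ingredients come from elsewhere. Lemma~\ref{lem:thick} is a form
of the Sauer inequality of Hanneke, Meng, Moran and Shaeiri \cite{HMMS}.
Lemma~\ref{lem:pin} uses the pinning argument of Montanari \cite{Mon} and of
Raghavendra and Tan \cite{RT}. The labels in Lemma~\ref{lem:middle} are
modelled on Wyner's soft covering \cite{Wyn}. Lemma~\ref{lem:cover} is in the
spirit of Talagrand's control by several points \cite{Tal} and of the thickness
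argument of Raz and McKenzie \cite{RM}. Lemma~\ref{lem:route} uses dependent
random choice \cite{FS}, and Lemma~\ref{lem:net} uses the exponential clocks of
Li and El Gamal \cite{LE} and Li and Anantharam \cite{LA}. Conjugating an
element by a setwise stabilizer of its support is a classical device, used also
in \cite{HS}. We quote without proof a covering theorem of Liebeck and Shalev
\cite{LS} and, for Theorems~\ref{thm:sharp} and~\ref{thm:approx} only, a
stability theorem of Becker and Chapman \cite{BC}.

\subsection{Future work}

In $\mathrm{SL}_n(\mathbb F_q)$ the subgroup is found already in $(AA^{-1})^2$
\cite{EKL}. Our number of factors is absolute but large, and we do not know
whether $(AA^{-1})^2$ suffices in $S_n$. Our argument uses conjugation in an
essential way, so it does not apply to $\mathbb F_2^n$.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects preliminaries. We establish exchangeability
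in Section~\ref{sec:exch}, convert it into a subgroup in
Section~\ref{sec:subgroup}, and prove Theorem~\ref{thm:young} in
Section~\ref{sec:merge}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:main}, and Theorems~\ref{thm:sharp} and~\ref{thm:approx} in
Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Omega$ is a set of $n$ points and permutations act on the left.
For $\Delta\subseteq\Omega$ we regard $\Sym(\Delta)$ as the subgroup fixing
$\Omega\setminus\Delta$ pointwise. Logarithms are natural, $\|\cdot\|$ is the
$\ell^1$ norm, and implied constants are absolute unless they carry a
subscript.

\subsection{Product sets}

The first two parts of the next lemma follow from the pigeonhole principle, and
the third from Ruzsa's triangle inequality.

\begin{lem}\label{lem:basic}
Let $S$ be a symmetric subset of a finite group $G$.
\begin{enumerate}
\item If $S$ meets at most $M$ left cosets of $L\le G$, then
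$|S^2\cap L|\ge|S|/M$. In particular, $S^2\cap L$ is at least as dense in $L$
as $S$ is in $G$.
\item If $\pi$ is a homomorphism on $G$, then
$|S|\le|\pi(S)|\,|S^2\cap\ker\pi|$, and $|XY|\ge|\pi(X)|\,|Y\cap\ker\pi|$ for
all $X,Y\subseteq G$.
\item For all $k\ge1$ we have $|S^k|\le(|S^3|/|S|)^k|S|$.
\end{enumerate}
\end{lem}

\subsection{Covering alternating groups}

The following is a special case of \cite[Thm.~1.1]{LS}.

\begin{thm}\label{thm:LS}
There exists $k_0\in\N$ such that if $K$ is a conjugation invariant subset of a
finite nonabelian simple group $T$ and $|K|\ge|T|^{1/2}$, then $K^{k_0}=T$.
\end{thm}

Call a product of disjoint $3$-cycles a \emph{$3$-permutation}. For large
$|\Delta|$ there are more than $|\Alt(\Delta)|^{1/2}$ of these in
$\Alt(\Delta)$, and they always generate it. Hence every element of
$\Alt(\Delta)$ is a product of $O(1)$ $3$-permutations of $\Delta$.

\begin{lem}\label{lem:glue}
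If $|\Delta\cap\Delta'|\ge\max(6,\theta|\Delta\cup\Delta'|)$ with $\theta>0$,
then $\Alt(\Delta\cup\Delta')\subseteq(\Alt(\Delta)\Alt(\Delta'))^{O(1/\theta)}$.
\end{lem}

\begin{proof}
Split a $3$-permutation of $\Delta\cup\Delta'$ into $O(1/\theta)$ of them, each
with a support $\Sigma$ of size at most $|\Delta\cap\Delta'|-2$. Some element
of $\Alt(\Delta')$ maps $\Sigma\cap\Delta'$ into $\Delta\cap\Delta'$, and it
conjugates the corresponding factor into $\Alt(\Delta)$.
\end{proof}

\subsection{Entropy}

We write $\Ent$, $\Inf$ and $\KL$ for entropy, mutual information and relative
entropy. We use the chain rule, data processing, and Pinsker's inequality
$\|\nu-\nu'\|^2\le2\KL(\nu\,\|\,\nu')$. Let $\nu$ be a distribution on a finite
set $G$, and let $\upsilon$ be the uniform distribution. Jensen's inequality
gives, for $f\ge0$,
\begin{equation}\label{eq:gibbs}
\log\E_\upsilon f\ge\E_\nu\log f-(\log|G|-\Ent(\nu)).
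\end{equation}
Since $r\log r\le(r-1)(1+\log r)$ for $r\ge1$, we also have
\begin{equation}\label{eq:fannes}
\log|G|-\Ent(\nu)\le(1+\log|G|)\,\|\nu-\upsilon\|.
\end{equation}

\subsection{Thick sets of coordinates}

Let $F\subseteq\prod_{p\in\Omega}\Sigma_p$ be nonempty, where $|\Sigma_p|=m_p$,
and fix integers $1\le\ell_p\le m_p$. A \emph{line in direction $p$} is obtained
by fixing all coordinates except $p$. Call $P\subseteq\Omega$ \emph{thick} if
the projection $F|_P$ has a nonempty subset $F'$ such that, for every $p\in P$,
each line in direction $p$ that meets $F'$ contains more than $\ell_p$ of its
points. We include a proof of the following form of \cite[Thm.~2.1]{HMMS}, by
the polynomial method as there, because we need unequal alphabets.

\begin{lem}\label{lem:thick}
We have $|F|\le\sum_{P\text{ thick}}\prod_{p\in P}m_p\prod_{p\notin P}\ell_p$.
\end{lem}

\begin{proof}
Identify each $\Sigma_p$ with a set of reals. The monomials $\prod x_p^{e_p}$
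with $e_p<m_p$ span the functions on $F$. Call $\{p:e_p\ge\ell_p\}$ the
\emph{high set} of such a monomial. It suffices to show that the monomials with
thick high sets already span.

If $P$ is not thick, we can exhaust $F|_P$ by deleting lines one at a time,
where a line in direction $p$ contains at most $\ell_p$ of the remaining
points. For a point $v$ deleted with such a line, take a polynomial in $x_p$ of
degree less than $\ell_p$, multiplied by the indicator of the line, that equals
$1$ at $v$ and vanishes at all other points present at that stage. By
triangularity these functions span the functions on $F|_P$. Each is a
combination of monomials in the variables of $P$ whose high sets are proper
subsets of $P$. So a monomial with high set $P$ agrees on $F$ with a
combination of monomials with smaller high sets. The empty set is thick, and
the lemma follows by induction.
\end{proof}

\section{Density implies exchangeability}\label{sec:exch}

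In Sections~\ref{sec:exch}--\ref{sec:merge} we fix $\cP$, $S$ and $d$ as in
Theorem~\ref{thm:young}, and we set $\zeta=1/300$. The word \emph{block} refers
to $\cP$, and $m$ denotes the size of the block $\Delta$ under discussion.

The \emph{weight} of $E\subseteq\Omega$ is $\wt(E)=\sum_{p\in E}\log|\cP(p)|$,
and $E$ is \emph{negligible} if $\wt(E)=O(d+n)$. A statement holds for
\emph{almost every block} if the union of the exceptional blocks is negligible.
We use three observations.
\begin{itemize}
\item Almost every block is larger than any prescribed absolute constant. We
therefore always assume that $m$ is large.
\item A negligible set contains less than half of almost every block.
\item Let $c>0$ be absolute. A random set that contains in expectation
$O(m^{1-c})$ points of each block has expected weight $O(n)$. In particular, if
a random construction fails in each block with probability $O(m^{-c})$, then
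some outcome succeeds in almost every block.
\end{itemize}

\begin{defn}
A \emph{$\gamma$-tiling} is a family of disjoint subsets of blocks, called
\emph{cells}, that cover all but a negligible set, and such that the cells in a
block of size $m$ have size $\lceil m^\gamma\rceil$.
\end{defn}

If $\nu$ is the law of a random map $\sigma$ and $\tau$ permutes its domain, we
write $\nu^\tau$ for the law of $\sigma\circ\tau$. The goal of this section is
the following.

\begin{prop}\label{prop:exch}
There are a $(\zeta/100)$-tiling $E_1,\dots,E_r$ and a random element of $S^4$
whose restriction to $\bigcup_jE_j$ has a law $\nu$ satisfying
\[
\|\nu-\nu^\tau\|\le|E_j|^{-10}\qquad\text{for all $j$ and all }\tau\in\Sym(E_j).
\]
\end{prop}

\subsection{Resampling coordinates}

Let $U$ be a random element of $S|_P$, the set of restrictions of elements of
$S$ to $P\subseteq\Omega$. For $y\in P$ define the random probability vector
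\[
g_U(y,t)=\Pr\bigl[U(y)=t\bigm|U|_{P\setminus\{y\}}\bigr],
\]
and put $g_U(y,t)=0$ for $y\notin P$. For distinct $y,y'\in P$, let
$\kappa(y,y')$ be the $\ell^1$ distance between the laws of
\[
\bigl(U|_{P\setminus\{y,y'\}},U(y),U(y')\bigr)\quad\text{and}\quad
\bigl(U|_{P\setminus\{y,y'\}},t,t'\bigr),
\]
where, given $U$, the points $t$ and $t'$ are drawn independently from
$g_U(y,\cdot)$ and $g_U(y',\cdot)$. For a second random element $X$ of $S|_P$,
let $\kappa'(y,y')$ be the $\ell^1$ distance between the law of $(X(y),X(y'))$
and the product of its marginals.

\begin{lem}\label{lem:pin}
There are a set $P$ with negligible complement and random elements $U,X$ of
$S|_P$ such that
\begin{equation}\label{eq:spread}
g_U(y,t)\le m^{\zeta-1},\qquad\Pr[X(y)=t]\le m^{\zeta-1}
\end{equation}
for every block $\Delta$, every $y\in\Delta\cap P$ and every $t$. Moreover,
almost every block meets $P$ and satisfies
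\begin{equation}\label{eq:kappa}
\sum_{y\ne y'\in\Delta\cap P}\bigl(\kappa(y,y')+\kappa'(y,y')\bigr)=O(m^{9/5}).
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:thick} to $S\subseteq\prod_p\cP(p)$ with
$\ell_p=\lfloor|\cP(p)|^{1-\zeta}\rfloor$. By \eqref{eq:W}, some thick set
$P_0$ has $\zeta\wt(\Omega\setminus P_0)\le d+3n$. Let $U_0$ be uniform on a
subset of $S|_{P_0}$ that witnesses thickness. Then
$g_{U_0}(y,t)\le m^{\zeta-1}$.

Independently in each large block with $|\Delta\cap P_0|\ge m/2$, order
$\Delta\cap P_0$ at random and select its first $s$ points, where $s$ is
uniform in $\{0,\dots,\lceil\sqrt m\rceil-1\}$. Let $R$ be the set of all
selected points, and put $P=P_0\setminus R$ and $U=U_0|_P$. Sample a value of
$U_0|_R$, and let $X$ have the law of $U$ conditioned on that value. Both
quantities in \eqref{eq:spread} are averages of values of $g_{U_0}$, so
\eqref{eq:spread} holds.

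Fix a block, its ordering, and the choices in the other blocks. Let $y$ be its
last point and $y'$ its $(s+1)$st point. By the chain rule, each of
\[
\Inf\bigl(U_0(y);U_0(y')\bigm|U_0|_{P\setminus\{y,y'\}}\bigr)
\quad\text{and}\quad\Inf\bigl(U_0(y);U_0(y')\bigm|U_0|_R\bigr)
\]
telescopes when summed over $s$, with sum at most $\log m$. Given $R$, the pair
$(y,y')$ is a uniform pair of distinct points of $\Delta\cap P$. By Markov's
inequality, with probability $1-O(m^{-1/20})$ both
$\Inf(U(y);U(y')\mid U|_{P\setminus\{y,y'\}})$ and $\Inf(X(y);X(y'))$ are at
most $m^{-2/5}$ on average over these pairs. Fix an outcome for which this
holds in almost every block.

Pinsker's inequality now bounds the sum of $\kappa'$. To treat $\kappa$,
condition on $U|_{P\setminus\{y,y'\}}$. Let $\nu_1,\nu_2$ be the laws of $U(y)$
and $U(y')$, and let $\eta$ be the distance of their joint law from
$\nu_1\otimes\nu_2$. Then
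$\E\|g_U(y,\cdot)-\nu_1\|=\E\|g_U(y',\cdot)-\nu_2\|=\eta$, so the law of
$(t,t')$ is within $2\eta$ of $\nu_1\otimes\nu_2$. Thus
$\kappa(y,y')\le3\E\eta$, and Pinsker's inequality applies again.
\end{proof}

\subsection{Labelling a middle permutation}

Fix $P,U,X$ as in Lemma~\ref{lem:pin}, and let $V$ be an independent copy of
$U$. In a block of size $m$ we use $N=\lceil m^{10\zeta}\rceil$ labels, and
different blocks use different labels. Given $h\in S^2$ and a partial labelling
$c$ of $\Omega$, define for $p\in P$ and each label $k$ the random vector
\[
u_{p,k}(t)=\sum_{x:\,c(x)=k}g_V(p,x)\,g_U(h(x),t).
\]

\begin{lem}\label{lem:middle}
We can choose $h$ and $c$ so that the unlabelled points form a negligible set,
$h(x)\in P$ for every labelled $x$, and every block that contains a labelled
point satisfies \eqref{eq:kappa} and
\begin{equation}\label{eq:rankone}
\E_{U,V}\sum_{p\ne p'\in\Delta\cap P}\sum_k
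\|u_{p,k}\otimes u_{p',k}-u_{p',k}\otimes u_{p,k}\|\le\frac{m^{2-\zeta/2}}{N}.
\end{equation}
\end{lem}

\begin{proof}
Take $X$ and a copy $X'$, independent of each other and of $U,V$. Extend them
to $a,a'\in S$ and set $h=a'a^{-1}$, so that $h(X(z))=X'(z)$ for $z\in P$.

Consider a block satisfying \eqref{eq:kappa} in which $Z=\Delta\cap P$ is
nonempty. Write $\Gamma(z,x)=\Pr[X(z)=x]$. Choose $z_1,\dots,z_N\in Z$
independently and uniformly, and define matrices on $\Delta\times\Delta$ by
\[
K(x,y)=\sum_{z\in Z}\Gamma(z,x)\Gamma(z,y),\qquad
K_k(x,y)=\frac{|Z|}{N}\Gamma(z_k,x)\Gamma(z_k,y),\qquad\hat K=\sum_{k=1}^NK_k.
\]
Each entry of $\hat K$ is an average of $N$ independent variables in
$[0,m^{2\zeta-1}]$ whose mean is the corresponding entry of $K$. Hence
\begin{equation}\label{eq:soft}
\E\|\hat K-K\|\le m^{1+2\zeta}N^{-1/2}\le m^{1-3\zeta}.
\end{equation}
Independently for each $z\in Z$, with $x=X(z)$ and $y=X'(z)$, give $x$ the
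label $k$ with probability
\[
\frac{K_k(x,y)}{\max(K(x,y),\hat K(x,y))},
\]
and leave it unlabelled with the remaining probability. The expected number of
$z$ for which no label is given is $\E\|(K-\hat K)_+\|\le m^{1-3\zeta}$. Then
erase the label of $x$ if $h(x)\notin P$; this does not affect the $u_{p,k}$.
The points with $x\notin X(P)$ or $h(x)\notin P$ have total weight at most
$2\wt(\Omega\setminus P)$.

Now fix $U$, $V$ and the $z_k$, and let $\bar u_{p,k}$ be the mean of $u_{p,k}$
over $X$, $X'$ and the labels. We have
\[
u_{p,k}(t)=\sum_{z\in Z}g_V(p,X(z))\,g_U(X'(z),t)\,1_{c(X(z))=k}.
\]
The summands lie in $[0,m^{2\zeta-2}]$, and those indexed by $z\ne z'$ have
covariance at most $2\kappa'(z,z')m^{4\zeta-4}$. By \eqref{eq:kappa} the sum
has variance $O(m^{4\zeta-4+9/5})$. Summing the standard deviations over $t$
and $k$ gives
\begin{equation}\label{eq:fluct}
\E\sum_k\|u_{p,k}-\bar u_{p,k}\|=O(m^{12\zeta-1/10}).
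\end{equation}
The mean is
\[
\bar u_{p,k}(t)=\sum_{x,y}g_V(p,x)\,g_U(y,t)\,K_k(x,y)\,
\frac{K(x,y)}{\max(K(x,y),\hat K(x,y))},
\]
where the sum is over the support of $K$. Let $v_{p,k}(t)\ge\bar u_{p,k}(t)$ be
the same sum without the last factor. By \eqref{eq:spread},
\begin{equation}\label{eq:bias}
\|v_{p,k}\|\le\frac{m^\zeta}{N},\qquad
\sum_k\|v_{p,k}-\bar u_{p,k}\|\le m^{\zeta-1}\|\hat K-K\|.
\end{equation}
As $K_k$ has rank one, $v_{p,k}$ is a scalar multiple of the vector
$\sum_y\Gamma(z_k,y)g_U(y,\cdot)$, which does not depend on $p$. Therefore
$v_{p,k}\otimes v_{p',k}=v_{p',k}\otimes v_{p,k}$. Since $\|u_{p,k}\|\le1$,
estimates \eqref{eq:soft}--\eqref{eq:bias} give
\[
\E\sum_k\|u_{p,k}\otimes u_{p',k}-v_{p,k}\otimes v_{p',k}\|
=O\bigl(m^{12\zeta-1/10}+m^{-\zeta}/N\bigr)=O(m^{-\zeta}/N),
\]
where we used $23\zeta<1/10$. So \eqref{eq:rankone} fails with probability
$O(m^{-\zeta/2})$. Erase all labels in the blocks where it fails. The
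unlabelled points now have expected weight $O(d+n)$, and we fix an outcome
attaining this bound.
\end{proof}

\subsection{Exchanging two points}

\begin{proof}[Proof of Proposition~\ref{prop:exch}]
Take $h$ and $c$ from Lemma~\ref{lem:middle}. For those $p\in P$ for which
$V(p)$ is labelled, set
\[
\lambda(p)=c(V(p)),\qquad\sigma(p)=U(h(V(p))).
\]
Then $\sigma$ is a restriction of an element of $S^4$. Its domain always has
negligible complement, because $V$ is injective and preserves the blocks. Let
$\nu_\lambda$ be the law of $\sigma$ given the partial labelling $\lambda$. Put
$e_\lambda(p,p')=\|\nu_\lambda-\nu_\lambda^{(p\,p')}\|$ if $\lambda$ gives $p$
and $p'$ the same label, and $e_\lambda(p,p')=0$ otherwise.

Fix distinct $p,p'\in\Delta\cap P$ in a block that contains labelled points.
Let $\rho$ record $\lambda$ and $\sigma$ outside $\{p,p'\}$. Let $\xi$ be the
law of $(\rho,\lambda(p),\sigma(p),\sigma(p'))$, restricted to the event that
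$p$ and $p'$ receive the same label; this is a subprobability measure. Then
$\E e_\lambda(p,p')$ is the distance between $\xi$ and its image under
exchanging the last two coordinates.

We modify the experiment twice. First replace $V(p),V(p')$ by independent
samples $x,x'$ from $g_V(p,\cdot)$ and $g_V(p',\cdot)$. This changes $\xi$ by
at most $\kappa(p,p')$. Both samples lie outside $V(P\setminus\{p,p'\})$, and
they coincide with probability at most $m^{\zeta-1}$. If they are distinct and
labelled, then $y=h(x)$ and $y'=h(x')$ are distinct points of $P$, and $\rho$
does not involve $U(y)$ or $U(y')$. Next replace these two values by
independent samples from $g_U(y,\cdot)$ and $g_U(y',\cdot)$. Since $U$ is
independent of $(V,x,x')$, this changes $\xi$ by at most
\[
2m^{\zeta-1}+m^{2\zeta-2}\sum_{y\ne y'\in\Delta\cap P}\kappa(y,y')
=O(m^{2\zeta-1/5}).
\]
In the modified experiment $\rho$ is determined by $(U,V)$. Given $(U,V)$, the
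other three coordinates equal $(k,t,t')$ with probability
$u_{p,k}(t)u_{p',k}(t')$. Hence \eqref{eq:kappa} and \eqref{eq:rankone} yield
\[
\E\sum_{p\ne p'\in\Delta\cap P}e_\lambda(p,p')
=O\bigl(m^{9/5+2\zeta}+m^{2-\zeta/2}/N\bigr)=O(m^{2-\zeta/2}/N).
\]
By Markov's inequality we can fix $\lambda$ so that this sum is at most
$m^{2-\zeta/3}/N$ in almost every block.

In such a block, call two points with the same label \emph{close} if
$e_\lambda(p,p')\le m^{-\zeta/6}$. At most $m^{2-\zeta/6}/N$ ordered pairs with
the same label are not close. Let $b=\lceil m^{\zeta/100}\rceil$. For as long
as possible, remove a cell consisting of a point and $b-1$ points close to it.
If $n_k$ points with label $k$ remain, then
$\sum_k(n_k-b)_+^2\le m^{2-\zeta/6}/N$. By Cauchy--Schwarz,
$\sum_kn_k\le Nb+m^{1-\zeta/12}$, so the cells form a tiling.

Every permutation $\tau$ of a cell is a product of at most $3b$ transpositions
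of close pairs. Thus
$\|\nu_\lambda-\nu_\lambda^\tau\|\le3bm^{-\zeta/6}\le b^{-10}$. Restricting
$\sigma$ to the union of the cells does not increase these distances.
\end{proof}

\section{From exchangeability to subgroups}\label{sec:subgroup}

\subsection{Covering a direct product}

The weights in the next lemma allow us to treat cells of different sizes
simultaneously.

\begin{lem}\label{lem:cover}
Let $G_1,\dots,G_r$ be finite groups and let $0<\omega_1\le\dots\le\omega_r$.
Let $\tau$ be a random element of $\prod_jG_j$ with support $B$, and put
\[
\Lambda=\sum_j\omega_j\bigl(\log|G_j|-\Ent(\tau_j\mid\tau_1,\dots,\tau_{j-1})\bigr).
\]
Then $B^5$ projects onto $\prod_{j\in J}G_j$ for some $J$ with
$\sum_{j\notin J}\omega_j=O(\Lambda)$.
\end{lem}

\begin{proof}
For $f\ge0$ on $G_1\times\dots\times G_j$ define recursively
\[
\Phi_0(f)=f,\qquad
\Phi_j(f)=\Phi_{j-1}\bigl((\E_{x_j\in G_j}f^{1/\omega_j})^{\omega_j}\bigr).
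\]
Applying \eqref{eq:gibbs} in each coordinate gives
$\log\Phi_r(1_B)\ge-\Lambda$. It therefore suffices to prove the following by
induction on $r$. For nonempty $B_1,\dots,B_5\subseteq\prod_{j\le r}G_j$ there
is a set $J$ such that $B_1\cdots B_5$ projects onto $\prod_{j\in J}G_j$ and
\[
\prod_{i=1}^5\Phi_r(1_{B_i})\le\prod_{j\notin J}(4/5)^{\omega_j}.
\]

The case $r=0$ is trivial. Otherwise put $\omega=\omega_r$. For
$x\in\prod_{j<r}G_j$, let $f_i(x)$ be the density in $G_r$ of the fibre of
$B_i$ over $x$. Set $B_i^+=\{f_i>0\}$, $B_i^-=\{f_i>1/2\}$ and
\[
\rho_i^\pm=\bigl(\Phi_{r-1}(1_{B_i^\pm})/\Phi_r(1_{B_i})\bigr)^{1/\omega}.
\]
The functional $f\mapsto\Phi_{r-1}(|f|^\omega)^{1/\omega}$ is an iterated $L^p$
norm with exponents $\omega/\omega_j\ge1$. Its value at $f_i$ is
$\Phi_r(1_{B_i})^{1/\omega}$. Since $f_i\le\frac12(1_{B_i^+}+1_{B_i^-})$, we
obtain $\rho_i^+\ge1$ and $\rho_i^++\rho_i^-\ge2$.

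If some $\rho_i^+\ge5/4$, apply the induction hypothesis to the five sets
$B_i^+$ and leave $r$ out of $J$. Otherwise use $B_i^-$ for two indices with
the smallest values of $\rho_i^+$, and $B_i^+$ for the other three. If
$1+\theta$ is the second smallest value, then $\theta\le1/4$, and the product
of the five corresponding ratios is at least $(1-\theta)^2(1+\theta)^3\ge1$. In
particular the chosen sets are nonempty. Over any five of their points, the
fibres are nonempty and two of them have density greater than $1/2$. The
product of these fibres is thus $G_r$, so we may add $r$ to the set $J$ given
by induction.
\end{proof}

\subsection{A subgroup with polynomial orbits}

Call a tiling \emph{realized} if $\prod_E\Alt(E)\subseteq S^{O(1)}$, where $E$
runs over its cells.

\begin{prop}\label{prop:small}
There is a realized $(\zeta/100)$-tiling.
\end{prop}

\begin{proof}
Take the cells $E_j$ and the law $\nu$ from Proposition~\ref{prop:exch}, ordered
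so that $b_j=|E_j|$ is nondecreasing. Put $G_j=\Sym(E_j)$. The group
$\prod_jG_j$ acts freely, by composition on the right, on injections defined on
$\bigcup_jE_j$. Fix a representative of each orbit, and write $\sigma\sim\nu$
as $\sigma_0\tau$, with $\sigma_0$ a representative and $\tau\in\prod_jG_j$.

Given $\sigma_0$ and the other coordinates of $\tau$, the expected distance of
the law of $\tau_j$ from uniform is
$\|\nu-\E_{\pi\in G_j}\nu^\pi\|\le b_j^{-10}$. Since conditioning reduces
entropy, \eqref{eq:fannes} gives
\[
\log|G_j|-\Ent(\tau_j\mid\sigma_0,\tau_1,\dots,\tau_{j-1})\le b_j^{-8}.
\]
With $\omega_j=b_j^2$, we can therefore fix $\sigma_0$ so that the conditional
law of $\tau$ has $\Lambda\le n$. Fix $\tau'$ in its support. Each value of
$\tau'^{-1}\tau=(\sigma_0\tau')^{-1}(\sigma_0\tau)$ is a restriction of an
element of $S^8$. Apply Lemma~\ref{lem:cover} to $\tau'^{-1}\tau$. As
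$\wt(E_j)=O(b_j^2)$, the cells outside $J$ have negligible union, and
\begin{equation}\label{eq:induce}
\text{every element of $\prod_{j\in J}G_j$ agrees on $\bigcup_{j\in J}E_j$
with an element of $S^{40}$.}
\end{equation}

It remains to control the action outside these cells. Let $T_j=\Alt(E_j)$ and
$L=\prod_{j\in J}T_j$. For $g\in L$, call $j$ \emph{bad} if the conjugacy class
$K_j$ of $g_j$ in $T_j$ has size less than $|T_j|^{1/2}$. The group $T_j$ has
at most $2^{b_j}$ classes, so for uniform $g$ this has probability at most
$|T_j|^{-1/3}$. Hence $\E\prod_{j\text{ bad}}|T_j|^{1/3}\le2^n$. Since
$S^2\cap L$ has density at least $e^{-d}$ in $L$, some $g\in S^2\cap L$
satisfies $\sum_{j\text{ bad}}\log|T_j|\le3(d+n)$. Its bad cells have
negligible union, because $\wt(E_j)=O(\log|T_j|)$.

As $g$ is supported on $\bigcup_{j\in J}E_j$, all its conjugates in $L$ lie in
$S^{82}$ by \eqref{eq:induce}. Consider the products $(aga^{-1})^{-1}a'ga'^{-1}$
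with $a,a'\in L$ trivial on the bad cells. They are trivial on the bad cells
and range over $\prod_{j\text{ not bad}}K_j^{-1}K_j$. By Theorem~\ref{thm:LS},
the $k_0$th power of this set is $\prod_{j\text{ not bad}}T_j$.
\end{proof}

\section{Merging cells}\label{sec:merge}

\subsection{Routing}

Let a set $\Theta$ be partitioned into \emph{rows} $R_1,\dots,R_N$ and also
into \emph{columns} $R_1',\dots,R_N'$. Let $Y$ and $Y'$ be the two alternating
Young subgroups. Call $E\subseteq\Theta$ \emph{routable} if
\[
\Alt(E)\subseteq\bigl((Y\cap\Sym(E))(Y'\cap\Sym(E))\bigr)^{k_1},
\]
where $k_1$ is a sufficiently large absolute constant. Subsets of rows are
routable. Permutations with disjoint supports commute, so a partition $\cQ$ of
$\Theta$ into routable sets satisfies $\Alt(\cQ)\subseteq(YY')^{k_1}$.

\begin{lem}\label{lem:route}
Let $F\subseteq\Theta$ have at most $M$ points in each $R_i\cap R_j'$, and
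write $|F|=\beta MN^2$. If $\beta^2M\ge2000N$, then $F$ has a routable subset
of size at least $\beta^4MN^2/1200$.
\end{lem}

\begin{proof}
If $\beta N<100$, then some row contains at least
$\beta MN\ge\beta^2MN^2/100$ points of $F$, which suffices. Assume
$\beta N\ge100$.

Put $w_{ij}=|F\cap R_i\cap R_j'|/M$ and $c_{ii'}=\sum_jw_{ij}w_{i'j}$. Call an
ordered pair $i\ne i'$ \emph{poor} if $c_{ii'}<\beta^2N/100$. Choose $j$
uniformly, and put each $i$ in a set $I_0$ independently with probability
$w_{ij}$. Then $\E|I_0|^2\ge\beta^2N^2$, while the expected number of poor
pairs in $I_0$ is at most $\beta^2N^2/100$. So for some outcome, $|I_0|^2$
exceeds $50$ times the number of poor pairs by at least $\beta^2N^2/2$. Delete
the indices with more than $|I_0|/20$ poor partners. This leaves a set $I$ of
size $u\ge0.6|I_0|\ge\beta N/3$. Join two distinct indices of $I$ if their pair
is not poor. Each index is then joined to all but at most $u/12+1\le u/7$
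members of $I$.

Let $q=\beta^2M/100\ge20N$. For each edge $\{i,i'\}$ and each column $j$, round
$qw_{ij}w_{i'j}/c_{ii'}$ down to an even integer. Reserve that many pairs, each
consisting of a point of $F\cap R_i\cap R_j'$ and a point of
$F\cap R_{i'}\cap R_j'$. All pairs can be taken disjoint, because the total
demand on $F\cap R_i\cap R_j'$ is at most
$Nqw_{ij}/(\beta^2N/100)=Mw_{ij}$. Each edge receives between $0.9q$ and $q$
pairs. Let $E$ be the union of the pairs. It has between $3qu/4$ and $qu$
points in each row indexed by $I$, so it has the required size. The involution
$\iota$ that exchanges the two points of every pair lies in $Y'\cap\Sym(E)$.

Call a $3$-permutation $\pi$ of $E$ \emph{light} if it moves at most $qu/10$
points of each row. Process the cycles of such a $\pi$ one at a time. For each
cycle we choose an index $i'\in I$, and we assign to each of its three points a
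previously unassigned point of $E$ in the same row whose image under $\iota$
lies in $R_{i'}$. To see that this is possible, consider one of the at most
three rows $R_i$ that meet the cycle. It excludes at most $u/7$ indices that
are not joined to $i$. It also excludes the indices $i'$ for which the edge
$\{i,i'\}$ has fewer than three unassigned points in $R_i$, and there are at
most $(qu/10)/(0.8q)=u/8$ of these. As $3(u/7+u/8)<u$, some $i'$ is available.

The assignment extends to some $y\in Y\cap\Sym(E)$, since each row has at least
two spare points with which to correct the parity. Conjugation by $\iota y$
puts each cycle of $\pi$ inside a row. Thus $\pi=(\iota y)^{-1}y'(\iota y)$
with $y'\in Y\cap\Sym(E)$.

Finally, every $3$-permutation of $E$ is a product of $40$ light ones. Indeed,
when its cycles are distributed greedily among $40$ classes, each of the rows
meeting a cycle excludes at most $11$ classes. Since every element of $\Alt(E)$
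is a product of $O(1)$ $3$-permutations, $E$ is routable.
\end{proof}

\begin{lem}\label{lem:merge}
Suppose that all rows and columns have size $b$, and that $N\le b^{1/10}$. Put
$n_{ij}=|R_i\cap R_j'|$ and $I_\Theta=\sum_{i,j}n_{ij}\log(n_{ij}N/b)\ge0$.
Then $\Theta$ has a partition $\cQ$ into routable sets with
\[
\sum_{p\in\Theta}\log\frac{|\Theta|}{|\cQ(p)|}=O(I_\Theta+|\Theta|).
\]
\end{lem}

\begin{proof}
The \emph{level} of a point of $R_i\cap R_j'$ is the least integer $s\ge0$ with
$n_{ij}\le2^sb/N$. Let $n_s$ be the number of points of level $s$. Each term of
$I_\Theta$ is at least $-b/N$, so $\sum_ssn_s=O(I_\Theta+|\Theta|)$.

For each nonempty level, apply Lemma~\ref{lem:route} repeatedly with
$M=2^sb/N\le2b$. While $x\ge64b^{3/4}$ points of the level remain, we have
$\beta^2M=x^2/(MN^4)\ge2000N$. Since $MN^2=2^s|\Theta|$, we can remove a
routable set $E$ with
\[
\log(|\Theta|/|E|)\le4\log(|\Theta|/x)+O(s+1).
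\]
The points left over become singletons, and they contribute
$O(b^{3/4}\log^2(2b))=O(|\Theta|)$ in total. The removed points of level $s$
contribute at most
\[
4\sum_{x=1}^{n_s}\log(|\Theta|/x)+O((s+1)n_s)
\le4n_s\log(|\Theta|/n_s)+O((s+1)n_s).
\]
Comparison with the distribution $2^{-s-1}$ gives
$\sum_sn_s\log(|\Theta|/n_s)\le\sum_s(s+1)n_s$, which completes the proof.
\end{proof}

\subsection{Bogolyubov inside a Young subgroup}

\begin{proof}[Proof of Theorem~\ref{thm:young}]
We first describe a merging step. Take a realized tiling and group some of its
cells into disjoint sets $\Theta$. Each $\Theta$ should consist of
$N\le b^{1/10}$ cells of size $b$ from one block; these are its rows. An
element $a\in L=\prod_\Theta\Sym(\Theta)$ defines columns $R_j'=aR_j$.

For each $\Theta$ there are at most $(b+1)^{N^2}\le e^{|\Theta|}$ possible
tables $(n_{ij})$. A uniform $a$ produces a given table with probability
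\[
\frac{(b!)^N}{(Nb)!}\prod_i\frac{b!}{\prod_jn_{ij}!}
\le\Bigl(\frac eN\Bigr)^{Nb}\prod_{i,j}\Bigl(\frac b{n_{ij}}\Bigr)^{n_{ij}}
=e^{|\Theta|-I_\Theta}.
\]
Since $S^2\cap L$ has density at least $e^{-d}$ in $L$, some $a\in S^2\cap L$
has $\sum_\Theta I_\Theta\le d+2n$. The product of all the row groups lies in
$S^{O(1)}$. So does the product of all the column groups, which is its
conjugate by $a$. Lemma~\ref{lem:merge} now partitions the sets $\Theta$ into a
family $\cQ$ with
\begin{equation}\label{eq:merged}
\Alt(\cQ)\subseteq S^{O(1)},\qquad
\sum_\Theta\sum_{p\in\Theta}\log\frac{|\Theta|}{|\cQ(p)|}=O(d+n).
\end{equation}

Suppose that we have a realized $\gamma$-tiling with
$\zeta/100\le\gamma\le0.9$. Group its cells using $N=\lfloor b^{1/10}\rfloor$.
This leaves out $O(m^{0.99})$ points of each block, and
$|\Theta|\ge m^{1.1\gamma}/2$. By \eqref{eq:merged}, the points with
$|\cQ(p)|<m^{1.05\gamma}$ form a negligible set. Cutting the other parts of
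$\cQ$ into cells gives a realized $\gamma'$-tiling for any
$\gamma'\le1.04\gamma$. Starting from Proposition~\ref{prop:small}, an absolute
number of such steps yields a realized $0.9$-tiling, and one more yields a
realized $0.93$-tiling.

Now each block has $N\le m^{0.07}\le b^{1/10}$ cells, so we can let $\Theta$ be
the union of all of them. For almost every block, $|\Theta|\ge m/2$. Apply
\eqref{eq:merged} once more, and add the uncovered points to $\cQ$ as
singletons. Then $W(\cQ)\ge W(\cP)-O(d+n)$.
\end{proof}

\section{Polynomial Bogolyubov}\label{sec:main}

The additive term $n$ in Theorem~\ref{thm:young} matters only when $d$ is much
smaller than $n$. In that range we find one block that contains almost every
point. We interpret $s\log(en/s)$ as $0$ when $s=0$.

\begin{lem}\label{lem:giant}
There exists $c_0>0$ such that the following holds for large $n$. Let
$S\subseteq\Sym(\Omega)$ be symmetric with $\mu(S)\ge e^{-d}$, where
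$d\le c_0n$. Then $\Alt(\Omega\setminus\Sigma)\subseteq S^{O(1)}$ for a set
$\Sigma$ with $|\Sigma|\le n/4$ and $|\Sigma|\log(en/|\Sigma|)=O(d)$.
\end{lem}

\begin{proof}
We may assume $c_0\le1$. Theorem~\ref{thm:young} for the partition
$\{\Omega\}$ gives a set $\Delta$ of size at least $e^{-2C_1}n$ with
$\Alt(\Delta)\subseteq S^{C_1}$. Fix $\Delta'\subseteq\Delta$ of size
$\lfloor|\Delta|/2\rfloor$, and split $\Omega\setminus\Delta$ into $O(1)$
pieces of size at most $|\Delta'|$.

For each piece, match its points with distinct points of $\Delta'$. Let $L$ be
the direct product of the groups of order $2$ generated by the resulting
transpositions. Apply Lemma~\ref{lem:cover}, with unit weights, to a uniform
element of $S^2\cap L$. Here $\Lambda\le d$, so some $g\in S^{10}\cap L$ uses
all but $O(d)$ of the transpositions. The set $g\Delta$ contains
$\Delta\setminus\Delta'$ and all but $O(d)$ points of the piece. Applying
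Lemma~\ref{lem:glue} once per piece gives
$\Alt(\Omega\setminus\Sigma_0)\subseteq S^{O(1)}$, where $s=|\Sigma_0|=O(d)$.
Choose $c_0$ so that $s\le n/4$. We may assume $s>0$.

Choose $a\in S$ minimizing $u=|\Sigma_0\cap a\Sigma_0|$. A uniform permutation
has an intersection at least this large with probability at most $2^s(s/n)^u$.
Hence $u\log(n/s)\le d+s$, and so $u\log(en/u)=O(d+s)=O(d)$. Take
$\Sigma=\Sigma_0\cap a\Sigma_0$, and apply Lemma~\ref{lem:glue} to
$\Omega\setminus\Sigma_0$ and $\Omega\setminus a\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $S=AA^{-1}$ and $d=\log(1/\mu(A))$. If $\mu(A)>1/2$, then $S=S_n$. We may
thus assume that $d\ge\log2$, and then also that $n$ is large. If $d>c_0n$, the
result follows from Theorem~\ref{thm:young} and \eqref{eq:W}.

Otherwise take $\Sigma$ from Lemma~\ref{lem:giant}. The set
$S^2\cap\Sym(\Sigma)$ has density at least $e^{-d}$ in $\Sym(\Sigma)$, and
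$|\Sigma|=O(d)$. Theorem~\ref{thm:young} gives a partition $\cQ$ of $\Sigma$
such that $\Alt(\cQ)\subseteq S^{O(1)}$ has index $e^{O(d)}$ in $\Sym(\Sigma)$.
Then $\Alt(\Omega\setminus\Sigma)\times\Alt(\cQ)\subseteq S^{O(1)}$ has index
at most $2\binom n{|\Sigma|}e^{O(d)}=e^{O(d)}$ in $S_n$.
\end{proof}

\section{Approximate subgroups and the optimal exponent}\label{sec:sharp}

\subsection{Finding a Young subgroup of the right size}

The \emph{total correlation} of a random permutation $Z$ is
$\TC(Z)=\sum_p\Ent(Z(p))-\Ent(Z)\ge0$.

\begin{lem}\label{lem:net}
Let $Z,Z'$ be independent, identically distributed permutations of a set $Q$.
Suppose that $\tau\ge|Q|$, $\TC(Z)\le\tau$ and
$\Ent(Z'^{-1}Z)\le\Ent(Z)+\tau$. Then $Q$ has a partition $\cP$ with
$W(\cP)\le\Ent(Z)+O(\tau)$ such that some coset $\Sym(\cP)g$ contains at least
$e^{\Ent(Z)-O(\tau)}$ elements of the support of $Z$.
\end{lem}

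\begin{proof}
Let $\Gamma(p,x)=\Pr[Z(p)=x]$, a doubly stochastic matrix. The corresponding
matrix for $Z'^{-1}Z$ is $\Gamma_2=\Gamma\Gamma^{T}$. Let $F,F'\colon Q\to Q$
be random functions, all of whose values are independent, with matrices
$\Gamma$ and $\Gamma^T$. Then $\KL(Z\,\|\,F)=\KL(Z'^{-1}\,\|\,F')=\TC(Z)$. If
$F'\circ F$ equals a permutation $\pi$, then $F$ is injective, so
$\Pr[F'\circ F=\pi]\le\prod_p\Gamma_2(p,\pi(p))$. By data processing,
\[
\TC(Z'^{-1}Z)\le\KL(Z'^{-1}Z\,\|\,F'\circ F)\le2\TC(Z),
\]
and therefore
\begin{equation}\label{eq:double}
\sum_p\Ent(\Gamma_2(p,\cdot))-\sum_p\Ent(\Gamma(p,\cdot))\le2\tau.
\end{equation}

Let $\xi=(\xi_c)_{c\in Q}$ be independent exponential variables of mean $1$,
independent of $Z$. Let $\chi(x)$ be the $c$ that minimizes
$\xi_c/\Gamma(c,x)$, and let $\cP$ consist of the level sets of $\chi$. Then
$\Pr[\chi(x)=c]=\Gamma(c,x)$ and $\E[\xi_c\mid\chi(x)=c]=\Gamma(c,x)$. For
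uniform $x\in Q$ we obtain
\[
\E W(\cP)=|Q|\,\Ent(x\mid\chi(x),\xi)\le|Q|\,\Ent(x\mid\chi(x))
=\sum_c\Ent(\Gamma(c,\cdot))\le\Ent(Z)+\tau.
\]

For each $p$, list the elements $c$ in increasing order of
$\xi_c/\Gamma_2(p,c)$, and let $r_p$ be the position of $\chi(Z(p))$ in this
list. Conditioning on $\chi(x)=c$ and on $\xi_c$ makes the other variables
stochastically larger. So $c'\ne c$ precedes $c$ with conditional probability
at most $\xi_c\Gamma_2(p,c')/\Gamma_2(p,c)$. It follows that
\[
\E[r_p\mid Z(p)=x,\ \chi(x)=c]\le1+\rho,\qquad\text{where }
\rho=\Gamma(c,x)/\Gamma_2(p,c).
\]
The pair $(x,c)$ occurs with probability $\Gamma(p,x)\Gamma(c,x)$. Thus
$\E\rho^{-1}\le1$, and $\sum_p\E\log\rho$ is the left side of
\eqref{eq:double}. Since $\log(1+\rho)\le\log\rho+\rho^{-1}$, we get
$\sum_p\E\log r_p\le3\tau$. Comparison with the distribution proportional to
$r^{-2}$ gives $\Ent(r_p)\le2\E\log r_p+1$. Hence
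$\Ent(\chi\circ Z\mid\xi)\le7\tau$.

Fix $\xi$ so that $W(\cP)+2\Ent(\chi\circ Z)\le\Ent(Z)+15\tau$. The map
$\chi\circ Z$ determines the coset $\Sym(\cP)Z$, so
$\Ent(Z)\le W(\cP)+\Ent(\chi\circ Z)$. Therefore
$\Ent(\chi\circ Z)\le15\tau$, and some coset contains at least
$e^{\Ent(Z)-15\tau}$ elements of the support.
\end{proof}

\subsection{Sets of small tripling}

We use the following form of the theorem of Becker and Chapman
\cite[Thm.~1.2]{BC}.

\begin{thm}\label{thm:BC}
Let $Y$ be a finite group and let $\varphi\colon Y\to\Sym(\Omega)$. Suppose
that $\varphi(yy')$ and $\varphi(y)\varphi(y')$ differ at no more than $s\le n$
points for all $y,y'\in Y$. Then there are a set $\Omega^+\supseteq\Omega$ of
size $n+O(s)$ and a homomorphism $\psi\colon Y\to\Sym(\Omega^+)$ such that
$\psi(y)$ and $\varphi(y)$ differ at $O(s)$ points for every $y$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
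Put $T=n\log n$, $L=\lceil\delta^{-4}\rceil$ and $k=100C_1$. We take $n$ large
enough that $n\log(2L)\le\delta^4T$ and $n^{-\delta^2/2}\le\delta^2$.

\smallskip\noindent\emph{Step 1: layers.}
Let $X$ be uniform on $S$, and let $p_1,\dots,p_n$ be a random ordering of
$\Omega$. The numbers $\E\,\Ent(X(p_i)\mid X(p_1),\dots,X(p_{i-1}))$ are
nonincreasing, lie in $[0,\log n]$, and sum to $\log|S|$. Cut the ordering into
intervals $\Omega_1,\dots,\Omega_L$ of length at most $\lceil n/L\rceil$,
called \emph{layers}, and write $\Omega_{<j}=\bigcup_{i<j}\Omega_i$. By
telescoping, for some ordering
\begin{equation}\label{eq:layers}
\sum_j\sum_{p\in\Omega_j}\Ent\bigl(X(p)\bigm|X|_{\Omega_{<j}}\bigr)
\le\log|S|+\lceil n/L\rceil\log n.
\end{equation}
Let $G_j$ be the group of permutations that preserve every layer and fix
$\Omega_{<j}$ pointwise. It is normal in $G_1$. Put
$S_j^{(i)}=(S^i\cap G_j)|_{\Omega_j}$. Lemma~\ref{lem:basic} gives
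\begin{equation}\label{eq:chain}
\prod_j|S_j^{(k)}|\le|S^{kL}|\le e^{O(\delta^4T)}|S|.
\end{equation}

For each $j$, condition on a value of $X|_{\Omega_{<j}}$ and of the sets
$X(\Omega_1),\dots,X(\Omega_L)$. Pick $a\in S$ consistent with these values,
and let $Z_j=(a^{-1}X)|_{\Omega_j}$, a random element of $S_j^{(2)}$. Choose
the values so as to maximize $\Ent(Z_j)-\TC(Z_j)$. The sets $X(\Omega_i)$ have
joint entropy at most $n\log L$, so the chain rule and \eqref{eq:layers} give
\[
\sum_j\bigl(\Ent(Z_j)-\TC(Z_j)\bigr)\ge\log|S|-O(\delta^4T).
\]
Define
$\tau_j=\bigl(\log|S_j^{(k)}|-\Ent(Z_j)\bigr)+\TC(Z_j)+|\Omega_j|$, a sum of
three nonnegative terms. By \eqref{eq:chain}, $\sum_j\tau_j=O(\delta^4T)$.
Lemma~\ref{lem:net} applies to $Z_j$ and $\tau_j$ and yields a partition
$\cP_j$ of $\Omega_j$. With $B_j=S_j^{(4)}\cap\Sym(\cP_j)$,
\begin{equation}\label{eq:close}
\log|B_j|,\quad W(\cP_j)\quad\text{and}\quad\log|S_j^{(k)}|
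\quad\text{all equal }\Ent(Z_j)+O(\tau_j).
\end{equation}
In particular $\cP=\bigcup_j\cP_j$ satisfies $W(\cP)=\log|S|+O(\delta^4T)$.

\smallskip\noindent\emph{Step 2: stabilizing the large blocks.}
Let $\cP'$ consist of the blocks of $\cP$ of size at least $n^{\delta^2}$, and
let $P$ be their union. Let $G'\le G_1$ be the subgroup preserving each of
them. We claim that
\begin{equation}\label{eq:stab}
|S^4\cap G'|\ge e^{-O(\delta^2T)}|S|.
\end{equation}
Let $a\in S^2\cap G_1$, and let $\cR$ be the common refinement of $\cP$ and
$a\cP$. Since $B_j\cdot aB_ja^{-1}\subseteq S_j^{(12)}$, we have
$|\Sym(\cP_j)\cap\Sym(a\cP_j)|\ge|B_j|^2/|S_j^{(k)}|$. By \eqref{eq:close},
\begin{equation}\label{eq:refine}
W(\cP)-W(\cR)=W(a\cP)-W(\cR)=O(\delta^4T).
\end{equation}
Inside each block of $\cP$, number the parts of $\cR$ in decreasing order of
size, and let $i_p$ be the number of the part containing $p$. Then
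$i_p\le|\cP(p)|/|\cR(p)|$, so $\sum_p\log i_p=O(\delta^4T)$. The sum of
$\prod_pi_p^{-2}$ over all vectors of positive integers is at most $2^n$. Hence
there are $e^{O(\delta^4T)}$ possibilities for $\cR$.

By \eqref{eq:refine}, only $O(\delta^2n)$ points of $aP$ lie in parts of $\cR$
smaller than $n^{\delta^2/2}$. So $aP$ is a union of $O(\delta^2n)$ parts. The
tuple $(a\Delta)_{\Delta\in\cP'}$ is determined by $\cR$, the list of these
parts, and the block $\Delta$ belonging to each of them. It therefore takes
$e^{O(\delta^2T)}$ values. Since $|S^2\cap G_1|\ge L^{-n}|S|$,
Lemma~\ref{lem:basic} gives \eqref{eq:stab}.

\smallskip\noindent\emph{Step 3: the kernel.}
Let $\pi\colon G'\to\Sym(\cP')$ be the restriction to $P$. Put
$K=S^{k/4}\cap\ker\pi$ and $K_j=(K^2\cap G_j)|_{\Omega_j}$. Exposing an element
of $K$ one layer at a time shows that $|K|\le\prod_j|K_j|$. The elements of
$K_j$ fix $P\cap\Omega_j$ pointwise, while those of $B_j$ have at least
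$n^{-\delta^2|\Omega_j|}|B_j|$ distinct restrictions to it. Thus
\[
n^{-\delta^2|\Omega_j|}|B_j||K_j|\le|B_jK_j|\le|S_j^{(k)}|,
\]
and \eqref{eq:close} gives $|K|\le e^{O(\delta^2T)}$.

Colour $\Omega$ at random with $\lceil n^\delta\rceil$ colours. A permutation
that moves $s$ points preserves the colouring with probability at most
$n^{-\delta s/2}$. By a union bound, we can fix a colouring such that every
element of $K$ that preserves it moves $O(\delta n)$ points. Let $G''$ be its
stabilizer in $G'$, and put $S'=S^8\cap G''$. By \eqref{eq:stab} and
Lemma~\ref{lem:basic},
\[
|\pi(S')|\ge|S'|/|K|\ge e^{-O(\delta T)}|S|.
\]

\smallskip\noindent\emph{Step 4: lifting.}
By Step 1, $|\Sym(\cP')|\le e^{O(\delta^4T)}|S|$. So Theorem~\ref{thm:young}
gives a subgroup $Y=\Alt(\cQ)\subseteq\pi(S')^{C_1}$ of order at least
$e^{-O(\delta T)}|S|$. Choose $\varphi\colon Y\to S'^{C_1}$ with
$\pi\circ\varphi$ the identity. Each element
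$\varphi(yy')^{-1}\varphi(y)\varphi(y')$ lies in $K\cap G''$, and hence moves
$O(\delta n)$ points. Let $\psi$ be the homomorphism given by
Theorem~\ref{thm:BC}.

The permutation $\psi(y)^{-1}\varphi(y)$ moves $O(\delta n)$ points, so it
takes $e^{O(\delta T)}$ values. It is therefore constant on a set
$Y_0\subseteq Y$ of density $e^{-O(\delta T)}$. For $y,y'\in Y_0$ we have
\[
\psi(yy'^{-1})=\varphi(y)\varphi(y')^{-1}\in S^{16C_1}\cap G',
\]
and the image of this element under $\pi$ is $yy'^{-1}$. Applying
Theorem~\ref{thm:young} to $Y_0Y_0^{-1}\subseteq\Sym(\cQ)$ gives an alternating
Young subgroup $Y_1\subseteq(Y_0Y_0^{-1})^{C_1}$ of order at least
$e^{-O(\delta T)}|S|$. Then $\psi(Y_1)\subseteq S^{16C_1^2}$. Moreover
$\pi\circ\psi$ is the identity on $Y_1$, so $\psi(Y_1)\cong Y_1$.
\end{proof}

\begin{cor}\label{cor:coarse}
For every $\delta>0$ and every symmetric $S\subseteq S_n$, the set
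$S^{O_\delta(1)}$ contains a subgroup of order at least $n^{-\delta n}|S|$.
\end{cor}

\begin{proof}
For bounded $n$, a bounded power of $S$ is a subgroup. For any $\eta>0$, one of
the sets $S^{3^i}$ with $0\le i\le1/\eta$ has tripling at most $n^{\eta n}$.
Apply Theorem~\ref{thm:approx} to it, with $\eta$ small in terms of $\delta$.
\end{proof}

\subsection{The exponent $1+\epsilon$}

We first replace the loss $\delta n\log n$ in Corollary~\ref{cor:coarse} by one
that depends on the density.

\begin{lem}\label{lem:almost}
Let $\delta\in(0,1)$, and let $S\subseteq\Sym(\Omega)$ be symmetric with
$\mu(S)\ge e^{-d}$. Then $S^{O_\delta(1)}$ contains a subgroup of order at
least $e^{-O(\delta d+n)}|S|$.
\end{lem}

\begin{proof}
We may assume that $n$ is large. Put $D=d+n$. Theorem~\ref{thm:young} gives
$\Alt(\cQ)\subseteq S^{C_1}$ with $W(\cQ)\ge n\log n-O(D)$. Let
$\Delta_1,\dots,\Delta_t$ be the blocks of size at least $n^{0.9}$, let $Q$ be
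their union, and put $Q'=\Omega\setminus Q$ and $Y=\prod_i\Alt(\Delta_i)$. Then
$|Q'|\log n=O(D)$, and $Y$ has index $e^{O(D)}$ in $\Sym(Q)$.

Let $S_1$ be the set of elements of $S^2$ that preserve $Q$. By
Lemma~\ref{lem:basic},
\[
2^{-n}|S|\le|S_1|\le\bigl|S_1|_Q\bigr|\cdot|S_1^2\cap\Sym(Q')|.
\]
Corollary~\ref{cor:coarse} gives a subgroup of $\Sym(Q')$ inside
$S^{O_\delta(1)}$ whose order is at least $e^{-O(\delta D)}$ times the last
factor. It suffices to find a subgroup of $\Sym(Q)$ inside $S^{O_\delta(1)}$ of
order at least $e^{-O(\delta D+n)}\bigl|S_1|_Q\bigr|$, since we can then take
the direct product.

As $t\le n^{0.1}$, the group $Y$ has at most $(n+1)^{t^2}4^t\le e^n$ double
cosets in $\Sym(Q)$. For $a\in S_1$, the double coset of $a|_Q$ has the same
size as $Y\cdot aYa^{-1}$, which is contained in $R=S^{2C_1+4}\cap\Sym(Q)$.
Hence $|R|\ge e^{-n}\bigl|S_1|_Q\bigr|$. Since $Y\subseteq R$, some
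$R_1=R^{6^i}$ with $i=O(1/\delta)$ satisfies $|R_1^6|\le e^{\delta D}|R_1|$.

Let $Z$ be uniform on a largest double coset $YgY$ with $g\in R_1$. Then
$Z\in R_1^3$ and $\Ent(Z)\ge\log|R_1|-n$. With
$n_{ij}=|g\Delta_i\cap\Delta_j|$ we have
\[
\sum_{p\in Q}\Ent(Z(p))=\sum_{i,j}n_{ij}\log\frac{|\Delta_i||\Delta_j|}{n_{ij}},
\qquad\Ent(Z)=\log\frac{|Y|^2}{|Y\cap gYg^{-1}|}.
\]
So $\TC(Z)\le4n$ by \eqref{eq:W}, and Lemma~\ref{lem:net} applies with
$\tau=\delta D+4n$. It gives a Young subgroup of $\Sym(Q)$ of order at most
$e^{\Ent(Z)+O(\tau)}$ that contains at least $e^{\Ent(Z)-O(\tau)}$ elements of
$R_1^6$. Applying Theorem~\ref{thm:young} inside it completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $S=AA^{-1}$ and $d=\log(1/\mu(A))$, and let $\delta>0$ be small in terms of
$\epsilon$. Every third point along a geodesic in the Cayley graph of $S$ gives
a disjoint translate of $S$, so $S^{O(e^d)}$ is a subgroup. We may therefore
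assume that $d$, and hence $n$, is large in terms of $\delta$.

We construct a partition $\Omega=\Delta_1\cup\dots\cup\Delta_t\cup\Sigma$ with
$0\le t=O_\delta(1)$ such that
\begin{enumerate}
\item[(a)] $\Alt(\Delta_i)\subseteq S^{O_\delta(1)}$ for every $i$;
\item[(b)] $|\Sigma|\le\delta d$;
\item[(c)] the tuple $(a\Delta_1,\dots,a\Delta_t)$ takes $e^{O(\delta d)}$
values as $a$ ranges over $S$.
\end{enumerate}
This suffices. Indeed, by (c) and Lemma~\ref{lem:basic},
\[
|S^4\cap\Sym(\Sigma)|\ge e^{-O(\delta d)}|S|\Big/\prod_i|\Delta_i|!,
\]
and this set also has density at least $e^{-d}$ in $\Sym(\Sigma)$. Apply
Lemma~\ref{lem:almost} to it, and multiply the resulting subgroup by
$\prod_i\Alt(\Delta_i)$. By (a) and (b), we obtain a subgroup inside
$S^{O_\delta(1)}$ of order at least
$2^{-t}e^{-O(\delta d)}|S|\ge e^{-\epsilon d}|A|$.

Let $\theta_0>0$ be small in terms of $\delta$.

\smallskip\noindent\emph{Case 1: $d\le\theta_0n$.}
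Take $\Sigma$ from Lemma~\ref{lem:giant}, and let $s$ be its size. Since
$s\log(en/s)=O(d)$, we have $s\le\delta d$ once $\theta_0$ is small enough.
While some $a\in S$ has $|\Sigma\setminus a\Sigma|>\delta^2s$, replace $\Sigma$
by $\Sigma\cap a\Sigma$. This happens at most $\delta^{-2}$ times. By
Lemma~\ref{lem:glue}, (a) holds at the end for $t=1$ and
$\Delta_1=\Omega\setminus\Sigma$. The number of images of the final $\Sigma$
under $S$ is at most $\bigl(\sum_{i\le\delta^2s}\binom ni\bigr)^2=e^{O(\delta d)}$,
which gives (c).

\smallskip\noindent\emph{Case 2: $d>\theta_0n$.}
Take the partition given by Theorem~\ref{thm:main}. Let the $\Delta_i$ be its
blocks of size at least $\theta n$, and let $\Sigma$ be the union of the
others. The index of its Young subgroup is at least $(e\theta)^{-|\Sigma|}$, so
(b) holds if $\theta$ is small in terms of $\delta$.

Let $\eta>0$ be small in terms of $\delta,\theta_0,\theta$. Say that a set
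\emph{hits} another if they share at least $\eta n$ points. Perform the
following moves, with any $a\in S$ and any $i$, for as long as possible.
\begin{enumerate}
\item If $a\Delta_i$ hits two of the sets $\Delta_j$, merge those two.
\item If $a\Delta_i$ hits both $\Delta_j$ and $\Sigma$, transfer
$a\Delta_i\cap\Sigma$ from $\Sigma$ to $\Delta_j$.
\item If $a\Delta_i$ hits no $\Delta_j$, remove $a\Delta_i\cap\Sigma$ from
$\Sigma$ and make it a new set $\Delta_{t+1}$.
\end{enumerate}
As long as all $\Delta_j$ have size at least $\theta n/2$, we have
$t\le2/\theta$, and there have been at most $2/\theta$ moves of the third type.
Each such move lowers $\min_j|\Delta_j|$ by at most $t\eta n$, and the other
moves do not lower it. So for small $\eta$ the sizes stay above $\theta n/2$
throughout. There are at most $1/\eta$ moves of the second type and $3/\theta$
of the first. The process thus stops after $O_\delta(1)$ moves, and
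Lemma~\ref{lem:glue} gives (a).

At the end, each $a\Delta_i$ hits exactly one $\Delta_j$ and does not hit
$\Sigma$. The set $a^{-1}\Delta_j$ then hits only $\Delta_i$. Hence the
symmetric difference of $a\Delta_i$ and $\Delta_j$ has size at most $2t\eta n$.
The number of tuples in (c) is therefore at most
$\bigl(t\sum_{i\le2t\eta n}\binom ni\bigr)^t$, which for small $\eta$ is at
most $e^{\delta\theta_0n}\le e^{\delta d}$.
\end{proof}

\end{document}
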